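\documentclass[10pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\rs}{\operatorname{ss}}
\newcommand{\abs}[1]{\lvert#1\rvert}

\begin{document}

\title[Non-displaceable invisible sets]{Non-displaceable sets invisible to relative symplectic cohomology}
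\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that heaviness and relative symplectic cohomology do not decide stable displaceability, even when all coefficients are allowed. Every product of sufficiently many surfaces of positive genus contains a stably non-displaceable compact set which is not heavy over the integers. The obstruction is carried by a single Morava $K$-theory, whose prime and height can be prescribed.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A compact subset $K$ of a closed symplectic manifold $M$ is \emph{stably displaceable} if its product with the zero section can be displaced from itself by a Hamiltonian isotopy of $M\times T^*S^1$. Floer homology gives two general obstructions to this: the heaviness of Entov--Polterovich \cite{EP}, and the non-vanishing of the relative symplectic cohomology $SH_M(K;\Lambda)$ of Varolgunes \cite{Var}. Sun \cite{Sun} showed that the second implies the first for index bounded domains in symplectically aspherical manifolds. The two are now known to be the same.

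\begin{theorem}[\cite{EP,Var,MSV}]\label{known}
A compact set $K$ is heavy if and only if $SH_M(K;\Lambda)\neq0$. In that case $K$ is not stably displaceable.
\end{theorem}

For fixed coefficients the last implication cannot be reversed. The real projective plane in $\mathbb{C}P^2$ is heavy in characteristic two but not in characteristic zero, and some non-displaceable toric fibers become visible only after a bulk deformation \cite{FOOO}. In these examples Floer homology does detect the set once the coefficients are chosen well. This leaves the basic question of whether the theory is complete.

\begin{question}\label{q}
Suppose that $K$ is not heavy for any choice of coefficients. Is $K$ stably displaceable?
\end{question}

Our first result is a negative answer, in the aspherical setting of \cite{Sun}.

\begin{theorem}[Theorem \ref{t:main}]\label{main}
There is an integer $n_0$ with the following property. Let $M$ be a product of $n\geq n_0$ closed symplectic surfaces of positive genus, for example the standard torus $T^{2n}$. Then $M$ contains a compact set $K$ such that
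\begin{enumerate}
\item $K$ is not stably displaceable;
\item $K$ is not heavy over $\Z$, nor over any other commutative ring. In particular $SH_M(K;\Lambda)=0$ for every ground field.
\end{enumerate}
\end{theorem}

Since $\pi_2(M)=0$, the unit is the only non-zero idempotent of quantum cohomology over a field, and twisting by a closed two-form does not change the filtered Floer complexes of contractible orbits. The set $K$ can be taken to be a compact domain with smooth boundary (Corollary \ref{c:domain}).

What prevents the displacement of $K$ is stable homotopy theory. By a \emph{field spectrum} we mean $H\Q$, some $H\F_p$, or a Morava $K$-theory $\KK(p,h)$ with $p$ prime and $1\leq h<\infty$. Our sets lie near a Lagrangian torus and lift to $T^*T^n$. There, sheaves of spectra give a notion of \emph{$E$-visibility} for each field spectrum $E$ (Definition \ref{d:visible}), and visibility for any one $E$ obstructs stable displacement. Our second result says that none of the Morava $K$-theories can be dispensed with.

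\begin{theorem}[Theorem \ref{t:chrom}]\label{chrom}
Let $p$ be a prime and $h\geq1$. If $n\geq n_0(p,h)$, the set in Theorem \ref{main} can be chosen so that it is $E$-visible for $E=\KK(p,h)$ and for no other field spectrum.
\end{theorem}

Generalized cohomology theories have been used to constrain exact Lagrangians \cite{AK} and to improve lower bounds for fixed points and intersection points \cite{AB,HP}. In those settings ordinary Floer homology is already non-zero. To our knowledge, Theorem \ref{main} is the first non-displaceability result for which Floer homotopy theory succeeds and Floer homology fails over every ring. The dependence of spectral invariants on the ground ring was studied by Kawamoto--Shelukhin \cite{KaSh}.

Here is an outline of the proof. Fix a finite spectrum $W$. The field spectra fall into two classes, those with $E\otimes W=0$ and the others. We modify two transverse Lagrangian planes inside a ball so that they become disjoint, while the first still supports a sheaf for each field spectrum in one class and the second for each field spectrum in the other class (Proposition \ref{p:cross}). We insert this model where the zero section of $T^*T^n$ meets a fine net of cotangent fibers. The modified zero section is visible for one class. It is invisible for the other, because it avoids the modified fibers (Proposition \ref{p:block}). We use this twice, with the classes in opposite roles, and take $K=K_1\times K_2$. Both factors are visible to $\KK(p,h)$. On $K_1$ some integer multiple $N$ of the unit gains action. On $K_2$ the unit becomes divisible by $N$ with very little loss of action. So on the product the unit itself gains action, and $K$ is not heavy over $\Z$.

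The starting point of the local model is a Lagrangian disk of Abouzaid--Seidel \cite{AS}, whose Floer theory with a flat disk is that of a chosen finite complex. Lazarev--Sylvan \cite{LS} remove such disks from Weinstein domains to invert primes in the wrapped Fukaya category. Lazarev--Sylvan--Tanaka \cite{LST} develop this with localizations of spectra in view. Removing such disks from a cotangent bundle cannot by itself prove Theorem \ref{main}: a finite complex with non-zero rational homology is seen by every Morava $K$-theory. This is why we need a model in which the two planes can exchange roles. Our use of a net of fibers is close in spirit to Viterbo's inverse reduction inequalities \cite{Vit}.

\begin{remark}
The restriction on $M$ comes from our use of sheaves, which requires a covering by a cotangent bundle. The dimension is large and we have not tried to optimize it. We do not know whether $K$ can be a smooth Lagrangian submanifold.
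\end{remark}

\section{Floer theory and sheaf theory background}

\subsection{Hamiltonian Floer theory}
Let $M$ be a product of closed surfaces of positive genus. We use the cohomological conventions of \cite{Sun}. For a non-degenerate Hamiltonian $H$, the complex $CF(H)$ is the free abelian group on the contractible one-periodic orbits, and the differential increases the action. Write $CF_{\geq s}(H)$ for the subcomplex spanned by orbits of action at least $s$. For a commutative ring $R$ put
$$
HF_{[s,t)}(H;R):=H^*\big((CF_{\geq s}(H)/CF_{\geq t}(H))\otimes R\big).
$$
For $b\geq0$, inclusion induces the \emph{shift by $b$},
$$
HF_{[s,t)}(H;R)\to HF_{[s-b,t-b)}(H;R).
$$

For $R\neq0$, the spectral invariant $c_R(H)$ is the largest action of a cocycle in $CF(H)\otimes R$ representing the PSS image of the unit. It is monotone and $C^0$-continuous in $H$, so it extends to all Hamiltonians. For autonomous $H$ let $\mu_R(H)=\lim_k c_R(kH)/k$. Change of coefficients and the triangle inequality give
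\begin{equation}\label{e:ineq}
\min H\leq c_\Z(H)\leq c_R(H)\leq\mu_R(H).
\end{equation}

\begin{definition}
A compact set $K$ is \emph{heavy over $R$} if $\mu_R(H)\leq\max_KH$ for all $H\in C^\infty(M)$.
\end{definition}

Theorem \ref{known} is stated in \cite{MSV} in characteristic zero. As noted there, the proof works for any ground ring over which Floer theory is defined. For our $M$ this includes all fields.

For $M=M_1\times M_2$ and split Floer data we have $CF(H_1\oplus H_2)=CF(H_1)\otimes CF(H_2)$. Actions add, and the unit is the tensor product of the units.

\subsection{Finite spectra}
We write $\otimes$ for the smash product and $\Sp$ for the sphere spectrum. A field spectrum $E$ has the following properties \cite{HS}. First, $E\otimes E\neq0$. Second, $E\otimes W$ is a sum of shifts of $E$ for every spectrum $W$. Third, if $W$ is finite, then $E\otimes W$ vanishes if and only if the same holds for the Spanier--Whitehead dual of $W$.

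\begin{theorem}[Mitchell \cite{Mi}, Ravenel \cite{Ra}; see \cite{HS}]\label{t:type}
For every prime $p$ and every $h\geq1$ there is a finite spectrum $V_h$ such that the field spectra $E$ with $E\otimes V_h\neq0$ are exactly $H\F_p$ and the $\KK(p,j)$ with $j\geq h$.
\end{theorem}

For Theorem \ref{main} the case $h=1$ is enough. Then $V_1$ is the Moore spectrum $\Sp/p$, and $V_2$ is the cone of the Adams self-map of $\Sp/p$.

\subsection{The Tamarkin category}
For a manifold $X$, let $\cT(X)$ be the category of sheaves of spectra $A$ on $X\times\R_t$ which are unchanged by convolution in $t$ with $\Sp_{\{t\geq0\}}$. Write $(x,t;\xi,\tau)$ for covectors. Objects of $\cT(X)$ have microsupport in $\{\tau\geq0\}$. Conversely, a sheaf with microsupport in $\{\tau\geq 0\}$ belongs to $\cT(X)$ if, locally on $X$, it vanishes for $t\ll0$. The \emph{reduced microsupport} $\rs(A)\subset T^*X$ is the closure of the set of points $(x,\xi/\tau)$ with $(x,t;\xi,\tau)\in SS(A)$ and $\tau>0$. We use coordinates $(x,y)$ on $T^*X$.

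For a smooth function $g$ put $e^g:=\Sp_{\{t+g(x)\geq0\}}$. Its reduced microsupport is the graph of $dg$. Convolution with $e^g$ is an autoequivalence $S_g$ which shifts reduced microsupports by $dg$. For a spectrum $E$ put $E_X:=E\otimes e^0$.

Let $T_c$ be translation by $c$ in $t$. For $c\geq0$ there is a natural morphism $\iota_c:A\to T_cA$. We call $A$ \emph{$c$-torsion} if $\iota_c=0$, and \emph{torsion} if this holds for some $c$. If $E\neq0$ then $E_X$ is not torsion. We call $B$ a \emph{$c$-retract} of $A$ if $\iota_c:B\to T_cB$ factors through $A$. Restrictions, pull-backs and composition with kernels commute with $T_c$ and $\iota_c$, so they preserve these notions.

\begin{lemma}\label{l:tors}
\begin{enumerate}
\item An extension of an $a$-torsion object by a $c$-torsion object is $(a+c)$-torsion. So is a $c$-retract of an $a$-torsion object.
\item An object supported in $X\times I$, with $I$ a closed interval of length less than $c$, is $c$-torsion.
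\item If the cone of $A\to B$ is $c$-torsion, then $A$ is a $c$-retract of $B$ and $B$ is a $c$-retract of $T_cA$.
\item A sequential colimit of $c$-torsion objects is $2c$-torsion.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (1) and (3) follow from the naturality of $\iota_c$ and the long exact sequences of morphism groups. In (2) the object and its translate have disjoint supports. In (4) the colimit is the cone of a map between two direct sums of $c$-torsion objects.
\end{proof}

For a smooth map $\psi:X'\to X$ and $Z\subset T^*X$, put
$$
\psi^*Z:=\{(x',d\psi_{x'}^Ty)\mid(\psi(x'),y)\in Z\}.
$$
Let $J(x,y)=(y,-x)$ on $T^*\R^n$. The next theorem collects standard results \cite{KS,Tam,GS,GKS,AI}. For microlocal sheaf theory with coefficients in spectra, including the usual microsupport estimates, see \cite{RS,JT,Kuo,KSZ}.

\begin{theorem}\label{t:sheaf}
\begin{enumerate}
\item If $\rs(A)$ is proper over $X$, then $\rs(\psi^*A)\subset\psi^*\rs(A)$. We have $\rs(E\otimes A)\subset\rs(A)$, and $\rs(A\boxtimes A')\subset\rs(A)\times\rs(A')$, where $\boxtimes$ includes convolution in $t$.
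\item The Fourier transform $\cF:\cT(\R^n_x)\to\cT(\R^n_y)$, with kernel $e^{-\langle x,y\rangle}$, is an equivalence, and $\rs(\cF A)=J(\rs(A))$.
\item Let $X$ be closed. A compactly supported Hamiltonian $H$ on $T^*X$ has an invertible kernel $\cK_H\in\cT(X\times X)$ with $\rs(\cK_H\circ A)=\phi_H(\rs(A))$. For some $c$, the object $A$ is a $c$-retract of a translate of $\cK_H\circ A$.
\item If $G\geq0$ is autonomous and compactly supported, then $\cK_{-G}$ is inverse to $\cK_G$, and there is a continuation morphism $\cK_0\to\cK_G$. Let $\cC_G$ be its cone. Suppose that $A\in\cT(X\times X')$ and that $G$ equals a constant $L$ near the closure of the projection of $\rs(A)$ to $T^*X$. Then $\cC_G\circ A$ is the cone of $\iota_L:A\to T_LA$. In particular it is zero if $L=0$.
\item If $\rs(A)$ and $\rs(A')$ are compact and disjoint, then every morphism $A\to A'$ is zero.
\end{enumerate}
\end{theorem}

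We need the comparison with Floer theory only over ordinary fields.

\begin{theorem}[Guillermou--Viterbo, Appendix E of \cite{GV}; see also \cite{KSZ}]\label{t:GV}
Let $\F$ be a field and $H$ a compactly supported Hamiltonian on $T^*T^n$. For action windows not containing $0$, the filtered Floer cohomology of $H$ over $\F$, with orbits in all free homotopy classes, is the cohomology in the corresponding window of the sheaf of morphisms from $\cK_0$ to $H\F\otimes\cK_H$. This identification respects the maps between windows.
\end{theorem}

Thus translating the kernel moves the window, and $\iota_b$ induces the shift by $b$. Conventions in the literature differ by the sign of $H$ and by duality. Our use of the theorem is insensitive to both.

\begin{definition}\label{d:carry}
A closed set $Z\subset T^*X$ \emph{carries} a spectrum $E$, with constant $c$, if $E_X$ is a $c$-retract of some $A\in\cT(X)$ with $\rs(A)\subset Z$.
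\end{definition}

If $Z$ is proper over $X$ and carries $E$ over an open set containing the image of $\psi$, then $\psi^*Z$ carries $E$ with the same constant. Multiplying the fibers by $s>0$ corresponds to rescaling $t$, and multiplies the constant by $s$.

\section{Proofs}

Let $W$ be a finite spectrum. Some shift of $W$ is the suspension spectrum of a finite complex of some dimension $d$. We say that $n$ is \emph{large for $W$} if $n\geq2d+2$ for such a complex, so that it embeds in $S^{n-1}$. Let $\cE_0(W)$ be the class of field spectra with $E\otimes W=0$, and let $\cE_1(W)$ be the class of the remaining field spectra.

\subsection{Pulling two planes apart}
Let $n$ be large for $W$. Let $U_+\subset S^{n-1}$ be a smooth regular neighborhood of the embedded complex, and let $U_-$ be the closure of its complement. Choose a smooth function $f:\R^n\to\R$ which is homogeneous of degree two on $\{\abs x\geq1\}$, such that $0$ is a regular value of $f|_{S^{n-1}}$ and $U_\pm=\{\pm f\geq0\}\cap S^{n-1}$. By Euler's identity $df$ does not vanish on the sphere. Hence there is $\kappa>0$ with
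\begin{equation}\label{e:grad}
\abs{df(x)}\geq\kappa\abs x\qquad\text{for }\abs x\geq1.
\end{equation}

\begin{lemma}\label{l:fourier}
Put $A_\pm=\cF(e^{\pm f})$. For each $\rho>0$ there are $C_0,t_0$ such that the following hold over the ball of radius $\rho$.
\begin{enumerate}
\item $SS(A_\pm)\subset\{\abs\xi\leq C_0\tau\}$.
\item $A_\pm$ is zero for $t\leq-t_0$. For $t\geq t_0$ it is constant, with a stalk $W_\pm$.
\item For a field spectrum $E$, we have $E\otimes W_\pm=0$ if and only if $E\in\cE_0(W)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The sheaf $A_\pm$ is the direct image with compact supports, along $x$, of the constant sheaf on $\{t\pm f(x)-\langle x,y\rangle\geq0\}$. The non-zero covectors in the microsupport of the latter have components $\tau(\pm df(x)-y)$, $-\tau x$ and $\tau$ in the directions $x$, $y$ and $t$, with $\tau>0$. By the estimate for non-proper linear projections \cite[Theorem 1.16]{GS}, a covector in $SS(A_\pm)$ is a limit of the $(y,t)$-components of such covectors, along a sequence whose $x$-components tend to zero.

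If the limit has $\tau=0$, then $\tau x\to0$ by (\ref{e:grad}), so the limit is zero. If it has $\tau>0$, then $x$ stays bounded by (\ref{e:grad}), and the limit satisfies
$$
y=\pm df(x),\qquad t=\langle x,y\rangle\mp f(x),\qquad\xi=-\tau x
$$
for some $x$. For $\abs y\leq\rho$ both $x$ and $t$ are bounded. This proves (1), and shows that $A_\pm$ is locally constant for large $\abs t$.

It remains to compute the stalk $\Gamma_c(\{\pm f\geq-t\};\Sp)$ at $y=0$. For $t\ll0$ this set is homeomorphic to $\operatorname{int}U_\pm\times[0,\infty)$, so the stalk is zero. For $t\gg0$ the set is the complement of an open set $O\cong\operatorname{int}U_\mp\times\R$. By Atiyah duality, $\Gamma_c(O;\Sp)\to\Gamma_c(\R^n;\Sp)$ is a shift of $\Sigma^\infty_+O\to\Sp$. So $W_\pm$ is a shift of the reduced suspension spectrum of $U_\mp$. For $U_+$ this is a shift of $W$, and for $U_-$ it is a shift of the dual of $W$. This proves (2) and (3).
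\end{proof}

\begin{lemma}\label{l:model}
There is $C>0$ such that the disjoint closed sets
$$
\begin{aligned}
Z&=\{y=0,\ \abs{df(x)}\geq2\}\cup\{\abs x\leq C,\ 1\leq\abs{y-df(x)}\leq2\},\\
Z'&=\{y=df(x)\}
\end{aligned}
$$
have the following properties.
\begin{enumerate}
\item $Z$ carries every $E\in\cE_0(W)$.
\item $J(Z')$ is proper over the base, and over each ball it carries every $E\in\cE_1(W)$.
\end{enumerate}
The constants do not depend on $E$.
\end{lemma}
\begin{proof}
For (1), let $E\in\cE_0(W)$ and $B=E\otimes A_-$. Write $(u,v)$ for the base and fiber coordinates of the Fourier transformed space. Apply Lemma \ref{l:fourier} with $\rho=3$. Over $\{\abs u<3\}$ the sheaf $B$ is supported in $\{\abs t\leq t_0\}$. Choose a smooth function $g$ with $g=t_0+1$ for $\abs u\leq1$ and $g=-t_0-1$ for $\abs u\geq2$. Let
$$
O=\{(u,t)\mid\abs u<5/2,\ t<g(u)\},
$$
and consider the triangle $B_O\to B\to B'$, where $B'$ is the restriction of $B$ to the complement of $O$, extended by zero.

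Over $\{\abs u>2\}$ we have $B'=B$. Over $\{\abs u<1\}$ we have $B'=0$. Over $\{\abs u<5/2\}$ we have $B'=B\otimes\Sp_{\{t\geq g(u)\}}$. The non-zero covectors in the microsupports of both factors have $\tau>0$. So the product is non-characteristic, and its microsupport lies in the sum of the two. Thus $B'$ and $B_O$ belong to $\cT(\R^n)$. With $C=\max(C_0,\max\abs{dg})$ we get
$$
\rs(B')\subset\big(\rs(A_-)\cap\{\abs u\geq2\}\big)\cup\{1\leq\abs u\leq2,\ \abs v\leq C\}.
$$
The sheaf $B_O$ is supported in $\{\abs t\leq t_0\}$. By Lemma \ref{l:tors}, $B$ is a $(2t_0+1)$-retract of $B'$.

Now apply the equivalence $S_f\circ\cF^{-1}$. It sends $B$ to $E_{\R^n}$, and it acts on reduced microsupports by the substitution $u=y-df(x)$, $v=-x$. So it sends $B'$ to an object with reduced microsupport in $Z$. This proves (1).

For (2), properness follows from (\ref{e:grad}), and $\rs(A_+)=J(Z')$. Over a ball, restriction to $\{t\geq t_0\}$ gives a morphism $A_+\to W_+\otimes\Sp_{\{t\geq t_0\}}$ whose cone is supported in $\{\abs t\leq t_0\}$. By Lemma \ref{l:tors}, $J(Z')$ carries $W_+$ over that ball. It therefore carries $E\otimes W_+$. If $E\in\cE_1(W)$, a shift of $E$ is a direct summand of $E\otimes W_+$, so $J(Z')$ carries $E$.
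\end{proof}

We now make both sets standard at infinity. After that they play symmetric roles.

\begin{proposition}\label{p:cross}
Let $n$ be large for $W$, and let $\cE$ be either $\cE_0(W)$ or $\cE_1(W)$. There are numbers $r,c>0$ and disjoint closed sets $Y,Y'\subset T^*\R^n$ such that
\begin{enumerate}
\item outside the open ball of radius $r$ in $\R^{2n}$, the set $Y$ lies in $\{y=0\}$ and $Y'$ lies in $\{x=0\}$;
\item $Y=\psi^*Y_0$, where $\psi:\R^n\to\R^n$ is smooth and supported in $\{\abs x<r\}$, the set $Y_0$ is proper over $\R^n$, and $Y_0$ carries every $E\in\cE$ over a ball containing the image of $\psi$;
\item $J(Y')$ carries every field spectrum $E\notin\cE$, with constant $c$.
\end{enumerate}
\end{proposition}
\begin{proof}
The set $Z$ lies in $\{\abs y\leq C_1\}$ for some $C_1$. Choose a compactly supported smooth map $\psi_1:\R^n\to\R^n$ which is the identity near the closed ball of radius $C_1$. Put $Z_1'=J^{-1}(\psi_1^*J(Z'))$. This set agrees with $Z'$ on $\{\abs y\leq C_1\}$, so it is disjoint from $Z$. It lies in $\{x=0\}$ outside a compact set, hence in $\{\abs x\leq C_2\}$ for some $C_2$.

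Next choose a compactly supported $\psi_2$ which is the identity near the closed ball of radius $C_2$, and put $Z_1=\psi_2^*Z$. It agrees with $Z$ on $\{\abs x\leq C_2\}$, so it is disjoint from $Z_1'$. It lies in $\{y=0\}$ outside a compact set. By Lemma \ref{l:model} and pull-back, $Z_1$ carries all of $\cE_0(W)$ and $J(Z_1')$ carries all of $\cE_1(W)$, over the whole base and with a uniform constant.

For $\cE=\cE_0(W)$ take $(Y,Y')=(Z_1,Z_1')$. For $\cE=\cE_1(W)$ take $(Y,Y')=(J(Z_1'),J(Z_1))$. In this case $J(Y')=-Z_1$ is the pull-back of $Z_1$ by $x\mapsto-x$, so (3) holds.
\end{proof}

\subsection{The building blocks}
Let $T^n=\R^n/\Z^n$. We write $\pi$ for the projection $\R^n\to T^n$ and for the induced map of cotangent bundles.

\begin{proposition}\label{p:block}
Let $n$ be large for $W$, and let $\cE$ be either $\cE_0(W)$ or $\cE_1(W)$. Let $b>0$ and $0<\delta<1$. There is a compact set $K\subset T^*T^n$, with an open neighborhood $O\subset\{\abs y<\delta\}$, such that
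\begin{enumerate}
\item $K$ carries every $E\in\cE$;
\item $E\otimes\cC_G$ is $b$-torsion for every field spectrum $E\notin\cE$ and every $G\geq0$ with compact support in $O$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $Y,Y',Y_0,\psi,r,c$ from Proposition \ref{p:cross}. Choose an integer $k\geq2$, and then $\eta>0$, such that
$$
(n+1)\Big(\eta^2c+\frac{2\sqrt n}k\Big)\leq b,\qquad\eta r<\min\Big(\delta,\frac1{4k}\Big).
$$
Let $\Gamma=\frac1k\Z^n$. For $a\in\Gamma$ put $Y_a=(a,0)+\eta Y$ and $Y_a'=(a,0)+\eta Y'$, where $\eta$ scales both $x$ and $y$.

Define $\Psi:T^n\to\R^n$ by $\Psi(x)=\psi((x-a)/\eta)$ on the ball of radius $\eta r$ around each $a\in\Gamma$, and by zero elsewhere. Let $K$ be the pull-back by $\Psi$ of the set obtained from $Y_0$ by multiplying the fibers by $\eta^2$. Then (1) holds. Over the ball around $a$ the set $K$ agrees with $Y_a$, and elsewhere it lies in the zero section. The set $Y_a'$ lies over that ball, so its image is disjoint from $K$. Hence
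$$
O:=\{\abs y<\delta\}\setminus\bigcup_{a\in\Gamma}\pi(Y_a')
$$
is an open neighborhood of $K$.

Let $E$ and $G$ be as in (2). Consider the functor
$$
\Phi:\cT(\R^n_y)\to\cT(T^n),\qquad\Phi(A)=\cC_G\circ\pi_!\cF^{-1}A.
$$
It is given by a kernel on $T^n\times\R^n_y$, so it can also be applied to families. The restriction of this kernel to $T^n\times\{y_0\}$ is a shift of $\cC_G\circ\pi_!e^{\langle\cdot,y_0\rangle}$. The reduced microsupport of $\pi_!e^{\langle\cdot,y_0\rangle}$ lies in the torus $\{y=y_0\}$. By Theorem \ref{t:sheaf}(4) the restriction vanishes for $\abs{y_0}\geq\delta$. Therefore $\Phi(A)$ depends only on the restriction of $A$ to the unit ball.

Fix $a\in\Gamma$ and put $e_a=e^{-\langle a,\cdot\rangle}\in\cT(\R^n_y)$. Rescale the object provided by Proposition \ref{p:cross}(3) and apply $S_{-\langle a,\cdot\rangle}$. We get an object $A_a$ with $\rs(A_a)\subset J(Y_a')$, of which $E\otimes e_a$ is an $\eta^2c$-retract. The reduced microsupport of $\pi_!\cF^{-1}A_a$ lies in $\pi(Y_a')$, which misses the support of $G$. So $\Phi(A_a)=0$, and $E\otimes\Phi(e_a)$ is $\eta^2c$-torsion.

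Let $\Xi$ be a closed cube of side $1/k$ with vertex $a$. The Fourier transform of the skyscraper at $x$ is $e^{-\langle x,\cdot\rangle}$. So the restriction of $\cC_G$ to $T^n\times\pi(\Xi)$ is obtained by applying $\Phi$ to the family $e^{-\langle x,y\rangle}$, $x\in\Xi$. Put $d=\sqrt n/k$. For $x\in\Xi$ and $\abs y\leq1$ we have
$$
\{t\geq\langle x,y\rangle\}\supset\{t\geq\langle a,y\rangle+d\}\supset\{t\geq\langle x,y\rangle+2d\}.
$$
Over the unit ball, this family is therefore a $2d$-retract of the constant family $T_de_a$. By Lemma \ref{l:tors}(1), the restriction of $E\otimes\cC_G$ to $T^n\times\pi(\Xi)$ is $(\eta^2c+2d)$-torsion.

Finally, filter the second factor $T^n$ by the skeleta of the cubical decomposition with vertices $\pi(\Gamma)$. This presents $E\otimes\cC_G$ as an iterated extension of $n+1$ objects. Each is a direct sum of restrictions to products of $T^n$ with open cells, extended by zero. Each is $(\eta^2c+2d)$-torsion, and (2) follows.
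\end{proof}

\subsection{Passing to the closed manifold}
Let $M=\Sigma_1\times\dots\times\Sigma_n$, and choose a non-contractible simple closed curve in each factor. The covering of $\Sigma_i$ associated with this curve is an annulus with infinite area on both sides of the closed lift. So it is symplectomorphic to $T^*S^1$, with the closed lift as zero section. We get a symplectic covering map $T^*T^n\to M$. Fix $0<\delta<1$ so small that it is injective on $\{\abs y\leq3\delta\}$, and regard this set as a subset of $M$.

\begin{lemma}\label{l:floer}
Let $K$ and $O$ be given by Proposition \ref{p:block}, with $b\leq1/3$. There are a non-degenerate Hamiltonian $H$ and an autonomous function $\widehat H$ on $M$ such that
\begin{enumerate}
\item $-1\leq H\leq\widehat H$, and $\widehat H<0$ on $K$;
\item for every prime field $\F$ with $H\F\notin\cE$ and all $s<t\leq8$, the shift by $3b$ vanishes on $HF_{[s,t)}(H;\F)$.
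\end{enumerate}
\end{lemma}
\begin{proof}
Choose $G$ supported in $O$ with $0\leq G\leq10$ and $G=10$ on $K$. We first work in $T^*T^n$. By Proposition \ref{p:block}(2) and Lemma \ref{l:tors}(3), $H\F\otimes\cK_G$ is a $b$-retract of $T_b(H\F\otimes\cK_0)$, and $H\F\otimes\cK_0$ is a $b$-retract of $H\F\otimes\cK_G$. Composing the latter with $\cK_{-G}$ shows that $H\F\otimes\cK_{-G}$ is a $b$-retract of $H\F\otimes\cK_0$. The zero Hamiltonian has no cohomology in windows that miss $0$. By Theorem \ref{t:GV}, the shift by $b$ vanishes on $HF_{[s,t)}(-G;\F)$ whenever $t<-b$.

Let $U=\{\abs y\leq2\delta\}$. Let $H$ be a non-degenerate perturbation of $10-b/2-G$ on $M$, at $C^0$-distance less than $b/4$. We take it to be a radial function of small positive slope near $\partial U$, and a $C^2$-small Morse function plus a constant outside $U$. Put $\widehat H=10-b/4-G$. Then (1) holds.

The orbits of $H$ outside $U$ have action greater than $9$. Floer cylinders between contractible orbits in $U$ stay in $U$, for an almost complex structure of contact type along $\partial U$. Indeed, the boundary circles of the part of a cylinder outside $U$ are contractible in $M$. They are then contractible in $U$, since $\pi_1(U)\to\pi_1(M)$ is injective. As $\pi_2(M)=0$, the symplectic area of that part is the integral of the Liouville form over its boundary. So the integrated maximum principle \cite[Lemma 2.2]{CO} applies as in the exact case; compare \cite{GT}.

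For $t\leq8$ the groups $HF_{[s,t)}(H;\F)$ and their shift maps are therefore computed inside $U$. They are the contractible summands of the groups of a perturbation of $-G$ on $T^*T^n$, with actions translated by $10-b/2$. A perturbation of size $b/4$ changes the required shift and the allowed range of $t$ by at most $b/2$. This gives (2).
\end{proof}

\subsection{The product}
Now we can prove Theorem \ref{main}.

\begin{theorem}\label{t:main}
Fix a prime $p$ and $h\geq1$. There is $n_0(p,h)$ such that every product $M$ of $n\geq n_0(p,h)$ closed symplectic surfaces of positive genus contains a compact set $K\subset\{\abs y<2\delta\}$ with the following properties.
\begin{enumerate}
\item As a subset of $T^*T^n$, it carries $\KK(p,h)\otimes\KK(p,h)$.
\item It is not stably displaceable in $M$.
\item There is $\widehat H\in C^\infty(M)$ with $\widehat H<0$ on $K$ and $c_\Z(\widehat H)\geq5$.
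\end{enumerate}
\end{theorem}

By (\ref{e:ineq}), part (3) implies that $K$ is not heavy over any ring. Theorem \ref{known} then gives $SH_M(K;\Lambda)=0$ over any field.

\begin{proof}
Take $V_h$ and $V_{h+1}$ from Theorem \ref{t:type}. Fix $n_1$ large for $V_h$. The spectra $V_{h+1}\vee\Sp/N'$ with $N'\geq1$ come from finite complexes of dimension independent of $N'$, so every sufficiently large $n_2$ is large for all of them. Write $M=M_1\times M_2$, where $M_i$ has $n_i$ factors.

\emph{The first factor.} Apply Proposition \ref{p:block} with $\cE=\cE_1(V_h)$ and $b=1/3$ to get $K_1\subset M_1$. The class $\cE$ contains $\KK(p,h)$ and does not contain $H\Q$. Let $H_1,\widehat H_1$ be given by Lemma \ref{l:floer}. By (\ref{e:ineq}) there is an integral cocycle $u_1\in CF_{\geq-1}(H_1)$ representing the unit. Its class in $HF_{[-2,7)}(H_1;\Q)$ is the shift by $1$ of its class in the window $[-1,8)$, so it vanishes. Clearing denominators, we find an integer $N\geq2$ and integral cochains with
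\begin{equation}\label{e:one}
Nu_1=dv+z_1,\qquad v\in CF_{\geq-2}(H_1),\quad z_1\in CF_{\geq7}(H_1).
\end{equation}

\emph{The second factor.} Let $m$ be the number of prime factors of $N$, counted with multiplicity. Let $N'$ be the largest divisor of $N$ prime to $p$, and put $W=V_{h+1}\vee\Sp/N'$. Apply Proposition \ref{p:block} with $\cE=\cE_0(W)$ and $b=1/(3m)$ to get $K_2\subset M_2$. This class contains $\KK(p,h)$. It does not contain $H\F_\ell$ for any prime $\ell$ dividing $N$. Let $H_2,\widehat H_2$ be given by Lemma \ref{l:floer}. For each such $\ell$, the shift by $1/m$ vanishes on $HF_{[s,t)}(H_2;\F_\ell)$ when $t\leq8$.

The group $\Z/N$ has a composition series of length $m$ with quotients $\F_\ell$. By the long exact coefficient sequences and induction, the shift by $1$ vanishes on $HF_{[-1,8)}(H_2;\Z/N)$. So an integral cocycle $u_2\in CF_{\geq-1}(H_2)$ representing the unit satisfies
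\begin{equation}\label{e:two}
u_2=Nw+dw'+z_2,\qquad w,w'\in CF_{\geq-2}(H_2),\quad z_2\in CF_{\geq7}(H_2).
\end{equation}
Applying $d$ gives $N\,dw=-dz_2$. Hence $dw\in CF_{\geq7}(H_2)$.

Put $K=K_1\times K_2$.

\emph{Proof of (3).} We may take $v$ and $w'$ of degree $-1$ and the other cochains of degree $0$. From (\ref{e:one}) and (\ref{e:two}),
$$
u_1\otimes u_2=d(v\otimes w+u_1\otimes w')+v\otimes dw+z_1\otimes w+u_1\otimes z_2.
$$
The last three terms have action at least $5$, $5$ and $6$. Their sum is an integral cocycle representing the unit, so $c_\Z(H_1\oplus H_2)\geq5$. Now take $\widehat H=\widehat H_1\oplus\widehat H_2$ and use monotonicity.

\emph{Proof of (1).} Both $K_1$ and $K_2$ carry $\KK(p,h)$. Take the external product of the two objects.

\emph{Proof of (2).} Let $X=T^n\times S^1$, and let $\widetilde K\subset T^*X$ be the product of $K$ with the zero section of $T^*S^1$. Let $E=\KK(p,h)\otimes\KK(p,h)$, which is non-zero. By (1) there is $A\in\cT(X)$ with $\rs(A)\subset\widetilde K$ of which $E_X$ is a $c$-retract. Since $E_X$ is not torsion, neither is $A$.

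Suppose that $K$ is stably displaceable in $M$. Lift the displacing isotopy to the covering $T^*X$ of $M\times T^*S^1$, and cut off its Hamiltonian outside the trace of $\widetilde K$. We get a compactly supported Hamiltonian $F$ with $\phi_F(\widetilde K)\cap\widetilde K=\emptyset$. By Theorem \ref{t:sheaf}(3), some $\iota_{c'}:A\to T_{c'}A$ factors through a translate of $\cK_F\circ A$. By Theorem \ref{t:sheaf}(5), every morphism from $A$ to such a translate is zero. So $A$ is torsion, a contradiction.
\end{proof}

\begin{remark}
The order of the choices matters. The integer $N$ is determined by $K_1$, and $K_2$ is then built at a scale fine enough to absorb all the prime factors of $N$. This is how we obtain a statement over $\Z$ while comparing sheaves with Floer theory only over fields.
\end{remark}

\section{Applications}

We first determine which theories detect the sets just constructed.

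\begin{definition}\label{d:visible}
Let $E$ be a field spectrum. A compact set $K\subset T^*T^n$ is \emph{$E$-visible} if there is $A\in\cT(T^n)$ with $\rs(A)\subset K$ such that $E\otimes A$ is not torsion.
\end{definition}

The proof of Theorem \ref{t:main}(2) shows that an $E$-visible set is not stably displaceable, in $T^*T^n$ or in any manifold covered by it.

\begin{theorem}\label{t:chrom}
The set $K$ constructed in Theorem \ref{t:main} is $E$-visible if and only if $E=\KK(p,h)$.
\end{theorem}
\begin{proof}
The set $K$ is $\KK(p,h)$-visible by Theorem \ref{t:main}(1), since $\KK(p,h)^{\otimes3}\neq0$.

Let $E\neq\KK(p,h)$. By Theorem \ref{t:type}, either $E\otimes V_h=0$ or $E\otimes V_{h+1}\neq0$. In the first case $E$ lies outside the class used to construct $K_1$. In the second it lies outside the class used to construct $K_2$. Let $K_i$ be the corresponding factor, and let $O$ and $b$ be as in Proposition \ref{p:block}.

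Suppose that $\rs(A)\subset K$. For each positive integer $L$ choose $G\geq0$ supported in $O$ and equal to $L$ near $K_i$. Let $\cC_G$ act in the $i$-th variable. By Theorem \ref{t:sheaf}(4) and Proposition \ref{p:block}(2), the cone of
$$
\iota_L:E\otimes A\to T_L(E\otimes A)
$$
is $b$-torsion for every $L$. The colimit of the sheaves $\Sp_{\{t\geq L\}}$ is zero and convolution preserves colimits, so the colimit of the $T_L(E\otimes A)$ is zero. The colimit of the cones is therefore the suspension of $E\otimes A$. By Lemma \ref{l:tors}(4), $E\otimes A$ is $2b$-torsion.
\end{proof}

Non-heaviness passes to small neighborhoods, so the singularities of $K$ play no role in the conclusion. Let $\mathcal L\subset M$ be the Lagrangian torus given by the product of the chosen curves.

\begin{corollary}\label{c:domain}
Let $M$ be as in Theorem \ref{main}. Every neighborhood of $\mathcal L$ contains a compact domain $D$ with smooth boundary such that
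\begin{enumerate}
\item $D$ is not heavy over any commutative ring, and $SH_M(D;\Lambda)=0$ over every field;
\item no Hamiltonian diffeomorphism of $M$ displaces $D$ from itself or from $\mathcal L$, and $D$ is not stably displaceable.
\end{enumerate}
\end{corollary}
\begin{proof}
Take $\delta$ small in Theorem \ref{t:main}. Let $D$ be a compact domain containing $K$, inside both the given neighborhood and $\{\widehat H<0\}$. Then (1) follows from Theorem \ref{t:main}(3), and $D$ is not stably displaceable because $K$ is not.

Suppose that $K$ can be displaced from $\mathcal L$. Lifting and cutting off as before, we get a compactly supported $F$ on $T^*T^n$ such that $\phi_F(K)$ misses the zero section. Let $E=\KK(p,h)\otimes\KK(p,h)$. By Theorem \ref{t:main}(1) and Theorem \ref{t:sheaf}(3), some $\iota_c$ on $E_{T^n}$ factors through an object with reduced microsupport in $\phi_F(K)$. By Theorem \ref{t:sheaf}(5), $E_{T^n}$ is torsion. This is a contradiction.
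\end{proof}

\end{document}
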